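\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Simply Connected Quasiregularly Elliptic Manifolds]{A Characterization of Simply Connected Quasiregularly Elliptic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, simply connected Riemannian $n$-manifold admits a nonconstant quasiregular mapping from $\R^n$ if and only if its real cohomology ring embeds in the exterior algebra of $\R^n$. The necessity of this condition is due to Heikkil\"a and Pankka, who refined the cohomology bound of Prywes. We show that it is sufficient, in every dimension and with no assumption of formality. This settles a problem that goes back to a question of Gromov from 1981. As a corollary, there are quasiregularly elliptic manifolds that are not formal and receive no map of nonzero degree from a torus.
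\end{abstract}
\maketitle

\section{Introduction}
Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\ge2$. A continuous map $f\colon\R^n\to M$ of class $W^{1,n}_{\mathrm{loc}}$ is \emph{quasiregular} if, for some constant $K$,
\[
\|Df\|^n\le KJ_f
\]
almost everywhere. When a nonconstant map of this kind exists, $M$ is called \emph{quasiregularly elliptic}. We determine all such manifolds with finite fundamental group.

\begin{theorem}\label{main}
Suppose that $\pi_1(M)$ is finite, and let $\widetilde M$ be the universal cover. Then $M$ is quasiregularly elliptic if and only if there is an injective homomorphism of graded algebras
\[
H^*(\widetilde M;\R)\longrightarrow{\textstyle\bigwedge^*}\R^n .
\]
\end{theorem}

Gromov \cite[p.~200]{Gr81} asked whether a simply connected manifold can fail to be quasiregularly elliptic. Bonk and Heinonen \cite{BH} bounded the Betti numbers in terms of $n$ and $K$. Prywes \cite{Pr} proved the sharp bound $\dim H^l(M)\le\binom nl$, which gave the first examples. Heikkil\"a and Pankka \cite{HP} strengthened his bound to an embedding of algebras, and this is the ``only if'' half of Theorem \ref{main}. Our contribution is the other half: in the simply connected case there is no further obstruction. In particular the smooth structure, the torsion and the Massey products of $M$ play no role.

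The following manifold is one of the test cases proposed by Manin and Prywes \cite[\S1]{MP}.

\begin{corollary}\label{seven}
Let $M^7$ be the pullback of the Hopf bundle $S^7\to S^4$ by a map $S^2\times S^2\to S^4$ of degree one. Then $M$ is quasiregularly elliptic, although it is not formal and receives no map of nonzero degree from $T^7$.
\end{corollary}
\begin{proof}
The manifold is simply connected. By the Gysin sequence, its cohomology in positive degrees has a basis $x_1,x_2\in H^2$, $y_1,y_2\in H^5$, $z\in H^7$, with $x_ix_j=0$ and $x_iy_j=\delta_{ij}z$. Sending $x_1,x_2,y_1,y_2$ to $e_{12},e_{13},e_{34567},-e_{24567}$ embeds this algebra in $\bigwedge^*\R^7$. It is known that $M$ is not formal \cite[p.~94]{FOT}, whereas the target of a map of nonzero degree from a torus is formal \cite{MSZ}.
\end{proof}

Gromov \cite[2.41]{Gr} calls $M$ \emph{elliptic} if some Lipschitz map $f\colon\R^n\to M$ has $\limsup_{R\to\infty} R^{-n}\int_{B(0,R)}J_f>0$. Manin and Prywes \cite{MP} ask whether closed elliptic manifolds are quasiregularly elliptic. Part (i) below answers this for finite fundamental groups.

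\begin{corollary}
For closed oriented manifolds with finite fundamental group:
\begin{enumerate}
\item[(i)] every elliptic manifold is quasiregularly elliptic;
\item[(ii)] a product of quasiregularly elliptic manifolds is quasiregularly elliptic;
\item[(iii)] if $N$ is quasiregularly elliptic and there is a map $N\to M$ of nonzero degree, then $M$ is quasiregularly elliptic.
\end{enumerate}
\end{corollary}
\begin{proof}
Pass to universal covers. For (i), the cohomology of an elliptic manifold embeds in $\bigwedge^*\R^n$ by \cite{BGM}; see also \cite[\S2]{MP}. For (ii), take the tensor product of two embeddings. For (iii), a map of nonzero degree is injective on real cohomology.
\end{proof}

Earlier constructions of quasiregular maps onto closed manifolds factor through a torus. Rickman \cite{Ri} treated $(S^2\times S^2)\#(S^2\times S^2)$, and Piergallini and Zuddas \cite{PZ} treated the remaining standard simply connected $4$-manifolds allowed by \cite{HP}. This gave a classification up to homeomorphism in dimension four. In higher dimensions few examples were known, among them $\mathbb{CP}^m$ \cite{LP}. Corollary \ref{seven} shows that a construction through the torus cannot prove Theorem \ref{main}.

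The closest result to ours concerns Lipschitz maps. Berdnikov, Guth and Manin \cite{BGM}, building on \cite{BM}, proved that a \emph{formal} simply connected manifold is elliptic if and only if its cohomology embeds in $\bigwedge^*\R^n$. We borrow their idea of modelling maps on constant forms, one skeleton at a time. Like them, we rely on Manin's shadowing principle \cite{Ma}. Two new difficulties arise. A quasiregular map must have positive degree at every place and scale, while their maps may degenerate on large sets. Also, without formality, constant forms do not satisfy the equations of the rational homotopy type. We do not treat infinite fundamental groups, and our maps are only locally Lipschitz.

Here is an outline of the proof. We replace maps to $M$ by solutions of a Maurer--Cartan equation for differential forms with values in a Lie algebra. Viewed from a large scale $1/t$, this equation is an $O(t)$ perturbation of one that depends only on the cohomology ring. The embedding gives a constant solution $\omega$ of the limiting equation, and hence solutions $g^*\omega$ for all linear maps $g$.

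We first show that a solution of the limiting equation with zero volume can be deformed, at a small cost in size, until it has the form $g^*\omega$ with $\det g=0$ outside a thin set. If a solution has a little positive volume, we can use that volume to make $\det g>0$ on the constant pieces. We then repeat the process inside the thin set, at a smaller scale. The errors caused by the lack of formality are collected along sparse walls inside the constant pieces. A shear pushes volume into these walls, after which they are handled like the thin set. In the end every cell of a graded mesh has bounded complexity and positive volume.

The shadowing principle turns this solution into a piecewise linear map, which still has folds. We remove them by cancelling negative sheets against positive ones. This adds $1$-handles to the source, and we cancel the handles by surgery on the branch set.

Section \ref{forms} introduces the forms and the tools from rational homotopy theory. Section \ref{refine} proves the deformation result, and Section \ref{iterate} carries out the iteration. Section \ref{branched}, which is independent of the preceding ones, removes the folds. Section \ref{proof} completes the proof of Theorem \ref{main}.

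\section{Differential Forms and Lie Models}\label{forms}
Until Section \ref{proof}, $M$ is simply connected, $n\ge4$, and we fix a smooth triangulation of $M$. We also fix an embedding $\iota\colon H^*(M;\R)\to\bigwedge^*\R^n$. After a linear change of coordinates, it sends the orientation class to $dx=dx_1\wedge\dots\wedge dx_n$.

Forms are flat forms in the sense of Whitney \cite{Wh}, that is, bounded forms with bounded differential. They pull back under Lipschitz maps, restrict to faces, and can be glued along faces; see \cite[\S2]{BM}. We write $|\cdot|$ for the supremum norm. A form \emph{vanishes} on a subcomplex if its restriction is zero. Abstract simplicial complexes carry the metric with unit edges.

\subsection{Solutions and gauges}
Let $\fL=\bigoplus_{j\ge1}\fL_j$ be the free graded Lie algebra on $\bigoplus_{p=2}^nH_p(M;\R)$, with $H_p$ placed in degree $p-1$. By a theorem of Chen \cite{Ch,Ha}, there are a differential $\partial=\partial_2+\partial_3+\cdots$ on $\fL$ and an $\fL$-valued form $\xi_M$ on $M$ with
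\[
d\xi_M+\partial\xi_M+\tfrac12[\xi_M,\xi_M]=0 .
\]
Here $\partial_\ell$ sends generators to brackets of length $\ell$, and $\partial_2$ is dual to the cup product. The linear part $\sum\xi_i\otimes X_i$ of $\xi_M$ consists of closed forms representing the basis dual to the generators $X_i$. Let $Z\in H_n$ be the fundamental class. Its coefficient in $\xi_M$ is an $n$-form $\vol$ with integral $1$.

Give $H_p$ the \emph{weight} $p$, and let $\delta_\lambda$ be the automorphism that multiplies weight $w$ by $\lambda^w$. The operator $\partial_\ell$ raises weight by $\ell-2$. So the differentials
\[
\partial^t=\partial_2+t\partial_3+t^2\partial_4+\cdots,\qquad 0\le t\le1,
\]
satisfy $\delta_\lambda\partial^t=\partial^{\lambda t}\delta_\lambda$. They preserve the subalgebra $\fL^k$ generated by $H_2,\dots,H_k$.

A \emph{$t$-solution} is a sum $\ph$ of $q$-forms with values in $\fL_{q-1}$ whose curvature $d\ph+\partial^t\ph+\frac12[\ph,\ph]$ is zero. Thus $\delta_\lambda$ takes $t$-solutions to $\lambda t$-solutions. A \emph{gauge} is a sum $a$ of $q$-forms with values in $\fL_q$. Gauges form a nilpotent group under the Campbell--Hausdorff product, and they act on $t$-solutions by the finite sum
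\begin{equation}\label{action}
e^a\ph=\ph+\sum_{j\ge0}\frac{(\operatorname{ad}a)^j}{(j+1)!}\bigl([a,\ph]-da-\partial^ta\bigr).
\end{equation}
The group is the same for all $t$. To \emph{cut off} a gauge is to multiply it by a Lipschitz function.

A $0$-solution with only linear terms is the same thing as an algebra homomorphism from $H^*(M;\R)$ to closed forms. So $\iota$ defines a constant $0$-solution $\omega$ on $\R^n$. For a linear map $g$ into $\R^n$ put $\omega_g=g^*\omega$. Note that $\delta_\lambda\omega_g=\omega_{\lambda g}$.

Let $\ph^{w,q}$ be the part of $\ph$ of weight $w$ and form degree $q$. We say that $\ph$ has \emph{size} $(N,h)$ if
\[
|\ph^{w,q}|\le N^wh^{-q}\quad\text{for all }w,q.
\]
Here $h$ may be a function. A gauge has size $(N,h)$ if both $a$ and $da$ satisfy this bound. The map $\delta_\lambda$ multiplies $N$ by $\lambda$. A bracket of degree $j$ and length $\ell$ has weight $j+\ell$, and $\ell\le j$. Hence $q\le w\le2q$ in all cases, and for $\lambda\ge1$,
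\begin{equation}\label{rules}
\text{size }(N,h)\Rightarrow\text{size }(\lambda N,\lambda h),\qquad
\text{size }(\lambda N,h)\Rightarrow\text{size }(N,h/\lambda^2).
\end{equation}
If $\ph$ and $a$ have size $(N,h)$ and $t\le N$, then $e^a\ph$ has size $(CN,h)$. So does $\chi a$, if $|\chi|\le1$ and $|d\chi|\le C/h$. A product of $J$ gauges of size $(N,h)$ has size $(CJN,h)$.

\begin{lemma}\label{poincare}
There is an exponent $C_*=C_*(n)$ with the following properties. Let $U$ be a convex set of dimension at most $n$ and diameter at most $R$, where $R\ge1$. Let $\ph,\psi$ be bounded by $B$, and let $C$ denote constants depending on $B$.
\begin{enumerate}
\item[(a)] If $\ph,\psi$ are $t$-solutions on $U$, then $\psi=e^a\ph$ with $|a|+|da|\le CR^{C_*}|\ph-\psi|$.
\item[(b)] If the curvature of $\ph$ on $U$ is at most $\eta\le1$, there is a $t$-solution within $CR^{C_*}\eta$ of $\ph$. If the curvature has no linear part, this solution has the same linear part as $\ph$.
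\item[(c)] If $\ph$ is a $t$-solution on $K\times[0,1]$, with $K$ a complex of dimension at most $n$, then $\ph|_{K\times1}=e^a(\ph|_{K\times0})$ with $|a|+|da|\le C$. The gauge vanishes on any subcomplex over which $\ph$ is pulled back from $K$.
\end{enumerate}
The same statements hold with values in $\fL^k$.
\end{lemma}
\begin{proof}
Let $I$ be the cone operator on $U$, so that $dI+Id=\mathrm{id}$ in positive degrees and $|I\beta|\le CR|\beta|$. Both $\partial^t$ and the bracket increase bracket length. So in (a) the part $\beta$ of $\psi-\ph$ of least bracket length is closed, and the gauge $-I\beta$ removes it. In (b) the part $\beta$ of the curvature of least length is closed by the Bianchi identity, and we subtract $I\beta$ from $\ph$. In both cases the process ends after at most $n$ steps. For (c), compare $\ph$ with the pullback of $\ph|_{K\times0}$ as in (a), taking for $I$ integration along $[0,1]$.
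\end{proof}

\subsection{Volume}
On a domain in $\R^n$ a solution has the form $\ph'+\theta\otimes Z$, where $\ph'$ has values in $\fL^{n-1}$ and $\theta=\theta(\ph)$ is an $n$-form. We call $\int_Q\theta$ the \emph{volume} of $Q$. For example, $\theta(\omega_g)=\det g\,dx$. A gauge $a$ changes $\theta$ by $-da_Z$, where $a_Z$ is the coefficient of $Z$. In particular, gauges with values in $\fL^{n-1}$ do not change $\theta$.

A gauge $\beta\otimes Z$ changes $\ph$ only by $-d\beta\otimes Z\pm\beta\otimes\partial^tZ$. This lets us \emph{move volume}. Let $U$ be a union of boundedly many cubes of side comparable to $1$, connected through faces. Let $\theta'$ be an $n$-form with $\int_U\theta'=\int_U\theta$. Then $\theta-\theta'=d\beta$, with $\beta$ vanishing on $\partial U$ and $|\beta|\le C|\theta-\theta'|$. So we can replace $\theta$ by $\theta'$ while changing $\ph$ only in $U$, and only by $C|\theta-\theta'|$.

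\subsection{From solutions to maps}
Solutions with values in a differential Lie algebra are the same as homomorphisms from its cochain algebra, which here is a Sullivan algebra of finite type, to forms \cite[\S23]{FHT}. A solution $\xi$ on a finite simply connected complex $P$ is a \emph{model} if this homomorphism is a quasi-isomorphism. For instance, $\xi_M$ is a model.

We use Manin's shadowing principle \cite[Theorem 4.1]{Ma}; for flat forms see \cite[\S6]{BM} and \cite[\S4]{BGM}. Fix a minimal model of $P$. Let $\ph$ be a homomorphism from it to forms on a complex $K$ of dimension at most $n$. Suppose that $\ph$ is bounded by $B$ on generators and is homotopic to the homomorphism induced by a map $K\to P$. The principle gives a $C$-Lipschitz map $K\to P$ whose induced homomorphism is joined to $\ph$ by a homotopy bounded by $C$. The constant depends on $B$, $n$ and the model, but not on $K$.

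\begin{theorem}[Manin]\label{shadow}
Let $\xi$ be a model on $P$, and let $B>0$. There is $C$ such that the following holds. For every solution $\ph$ with $|\ph|\le B$ on a finite contractible complex $K$ of dimension at most $n$, there are a map $f\colon K\to P$ and a gauge $a$ with
\[
f^*\xi=e^a\ph,\qquad |a|+|da|\le C.
\]
The map $f$ is simplicial on an iterated barycentric subdivision of $K$ of order independent of $K$ and $\ph$.
\end{theorem}
To deduce this form of the principle, note that all homomorphisms are homotopic when $K$ is contractible. The cochain algebra is homotopy equivalent to its minimal model by fixed maps and homotopies, which affect only the constants. Simplicial approximation adds one more bounded homotopy. Finally, Lemma \ref{poincare}(c) converts the homotopies into gauges.

\subsection{Meshes}
A \emph{mesh} on a cube is a finite decomposition into dyadic subcubes, called \emph{cells}, in which the sides of touching cells differ by a factor of at most $2$. We triangulate a mesh by coning off its faces from their centres, in order of increasing dimension. Up to similarity, only finitely many vertex stars occur. If $h$ is a positive $1$-Lipschitz function on the cube, bounded by its side, the Whitney construction gives a mesh whose cells have side comparable to $h$.

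\section{Refinement Principle}\label{refine}
The main result of this section says that a solution can be made bounded at a much finer scale, and constant on most of the domain, at an arbitrarily small power cost.

\begin{prop}\label{refinement}
For $1\le k\le n-1$ there is $\alpha_k\in(0,1]$ such that, for every $\eps>0$, the following holds with a constant $C$ depending on $\eps$. Let $K$ be a finite complex of dimension at most $n$, let $K_0$ be a subcomplex, and let $0<s\le1$. Let $\ph$ be an $\fL^k$-valued $0$-solution of size $(1,1)$ on $K$ and of size $(s,s)$ on $K_0$. Then there is an $\fL^k$-valued gauge $a$ of size $(Cs^{-\eps},1)$, vanishing on $K_0$, such that $\psi=e^a\ph$ satisfies:
\begin{enumerate}
\item[(i)] $\psi$ has size $(Cs^{1-\eps},s)$.
\item[(ii)] Each simplex $\sigma$ not in $K_0$ contains a closed set $E_\sigma\supset\partial\sigma$ whose $s$-neighbourhood in $\sigma$ has measure at most $Cs^{\alpha_k}$. On each component of $\sigma\setminus E_\sigma$ we have $\psi=\omega_g$, with $\operatorname{rank}g\le k$ and $|g|\le Cs^{-\eps}$.
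\end{enumerate}
\end{prop}

We also use this statement in rescaled form. Suppose that the simplices have bounded shape and diameter comparable to $h$, and that $\ph$ has size $(N,h)$ on $K$ and $(sN,sh)$ on $K_0$. Conjugating by $\delta_N$, we get a gauge of size $(Cs^{-\eps}N,h)$ and a solution of size $(Cs^{1-\eps}N,sh)$.

\smallskip\noindent\emph{Reduction to a simplex.}
The proposition, with or without (ii), follows from the case $(K,K_0)=(\sigma,\partial\sigma)$. Indeed, suppose that $\ph$ has size $(A,1)$ on $K$, and size $(As,s)$ on $K_0$ and on the $j$-skeleton. Apply that case, conjugated by $\delta_A$, to every $(j+1)$-simplex not in $K_0$. The gauges vanish on the boundaries, so they fit together. Extend them over the higher simplices by radial projection and a cut-off. This multiplies $A$ by $Cs^{-\eps}$ and does not disturb the $j$-skeleton or $K_0$. After $n$ steps we rename $\eps$.

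\smallskip
We argue by induction on $k$. The case $k=1$ is trivial, because $\fL^1=0$. In the next two lemmas we assume the proposition for $k-1$.

\begin{lemma}\label{absolute}
Proposition \ref{refinement} holds for $k$, with exponent $\alpha_{k-1}$, when $K$ is contractible and $K_0$ is empty.
\end{lemma}
\begin{proof}
The differential Lie algebra $(\fL^k,\partial_2)$ is defined over $\mathbb Q$. The reduced cohomology of its cochain algebra is dual to $H_2\oplus\dots\oplus H_k$. By Sullivan's realization theorem and \cite[Theorem 9.11]{FHT}, there is a finite simply connected complex $Y$ of dimension at most $k$ with an $\fL^k$-valued model $\xi$. For degree reasons, $\xi$ is the sum of an $\fL^{k-1}$-valued form and an $H_k$-valued $k$-form $\zeta$.

We first normalize $\xi$ on each $k$-simplex $\tau$ of $Y$. Since $\iota$ is injective, evaluation of $\omega$ maps the space of $k$-vectors of $\R^n$ onto $H_k$. So we can choose disjoint small $k$-simplices $\tau_i$ in the interior of $\tau$, and linear maps $g_i$ on them, with
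\[
\sum_i\int_{\tau_i}\omega_{g_i}=\int_\tau\zeta .
\]
Use Lemma \ref{poincare}(a) and a cut-off to make $\xi=\omega_{g_i}$ on $\tau_i$. This does not change $\int_\tau\zeta$. Now $\zeta$ has integral zero over the connected manifold $\tau\setminus\bigcup\operatorname{int}\tau_i$. There it equals $d\beta$, with $\beta$ vanishing on the boundary. After applying the gauge $\beta$, the model has values in $\fL^{k-1}$ on the complement $Y'$ of the interiors of all the $\tau_i$.

Subdivide $Y$ so that the $\tau_i$ are simplices. On $\partial\tau_i$ the model has only linear terms, so it has size $(Cs,s)$ for every $s$. Apply the proposition for $k-1$ to $Y'$, relative to the union of the $\partial\tau_i$. We obtain a gauge $b_s$ on $Y$ of size $(Cs^{-\eps},1)$ such that $\xi_s=e^{b_s}\xi$ satisfies (i), and satisfies (ii) on every simplex of $Y$.

Given $\ph$ on $K$, Theorem \ref{shadow} provides a simplicial map $f$ and a bounded gauge taking $\ph$ to $f^*\xi$. The gauge $f^*b_s$ then takes it to $f^*\xi_s$. On each simplex of the subdivision, $f$ is an affine surjection onto a simplex of $Y$. Properties (i) and (ii) pull back under such maps, once we add the boundaries of the small simplices to the exceptional sets.
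\end{proof}

Cutting off this gauge leaves a collar in which the solution is coarse. The next lemma overcomes this by refining in many steps, each time placing the collar in a region not yet used. A related passage through successive scales appears in \cite{BM}.

\begin{lemma}\label{relative}
Proposition \ref{refinement} holds for $k$ if (ii) is omitted.
\end{lemma}
\begin{proof}
It suffices to treat a simplex, which we identify with a cube $[-6,6]^e$ by a bi-Lipschitz map. Pull $\ph$ back by a Lipschitz self-map that is homotopic to the identity relative to the boundary and sends the complement of $Q_0=[-1,1]^e$ into the boundary. By Lemma \ref{poincare}(c), this is a bounded gauge transformation that is trivial on the boundary. After applying some $\delta_{1/C}$, we have a solution $\ph_0$ of size $(1,1)$ that has size $(s,s)$ outside $Q_0$.

Fix a small $r\le\frac12$, depending on $\eps$, and put $N_i=r^i$. Let $J$ be maximal with $N_J\ge s$. Let $Q_i=[-\rho_i,\rho_i]^e$, where $\rho_0=1$ and $\rho_{i+1}=\rho_i+2N_i$, so that $\rho_i\le5$. For $i\le J$ we construct solutions $\ph_i$ that equal $\ph_0$ outside $Q_i$ and have size $(N_i,N_i/A_i)$ on $Q_i$. We start with $A_0=1$.

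Outside $Q_i$ the solution $\ph_i$ has size $(N_i,N_i)$, by \eqref{rules}. So it has size $(N_i,h_i)$ everywhere, where
\[
h_i(x)=\min\{N_i,\ N_i/A_i+\dist(x,Q_i)\}.
\]
Apply Lemma \ref{absolute}, with parameter $r$, on a mesh adapted to $h_i$. It gives a gauge $a_i$ of size $(Cr^{-\eps}N_i,h_i)$ such that $e^{a_i}\ph_i$ has size $(Cr^{-\eps}N_{i+1},rh_i)$. If $r$ is small, \eqref{rules} shows that $e^{a_i}\ph_i$ has size $(N_{i+1},r^{3\eps}N_{i+1}/A_i)$.

Let $\chi$ equal $1$ within distance $N_i$ of $Q_i$, vanish outside $Q_{i+1}$, and satisfy $|d\chi|\le C/N_i$. Put $\ph_{i+1}=e^{\chi a_i}\ph_i$. Where $\chi\ne1$ we have $h_i=N_i$. There $\ph_{i+1}$ has size $(Cr^{-\eps}N_i,N_i)$, and hence size $(N_{i+1},N_{i+1}/C(r))$. The constant $C(r)$ does not involve $A_i$. We may therefore take
\[
A_{i+1}=\max\{r^{-3\eps}A_i,\ C(r)\},\qquad\text{so that}\qquad A_J\le C(r)s^{-3\eps}.
\]
Since $s\le N_J<s/r$, the solution $\ph_J$ has size $(Cs^{1-3\eps},s)$. By \eqref{rules}, each gauge $\chi a_i$ has size $(Cs^{-3\eps},1)$. There are $O(1+\log(1/s))$ of them, so their product has size $(Cs^{-4\eps},1)$.
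\end{proof}

\begin{proof}[Proof of Proposition \ref{refinement}]
Let $(K,K_0)=(\sigma,\partial\sigma)$ and $r=s^{1/2}$. By Lemma \ref{relative}, we may assume that $\ph$ has size $(Cr^{1-\eps},r)$. Subdivide $\sigma$ into simplices of bounded shape and diameter comparable to $r$. Lemma \ref{absolute}, with parameter $r$, gives a gauge of size $(Cr^{1-2\eps},r)$ that makes $\ph$ of size $(Cr^{2-2\eps},s)$. Cut it off by the simplexwise linear function that is $0$ at the vertices on $\partial\sigma$ and $1$ at the other vertices.

The resulting solution has size $(Cr^{1-2\eps},r)$ everywhere. It has size $(Cr^{2-2\eps},s)$ on the subcomplex formed by $\partial\sigma$ and the simplices disjoint from $\partial\sigma$. Apply Lemma \ref{relative} once more, relative to this subcomplex. This gives (i). For $E_\sigma$ take the simplices that meet $\partial\sigma$, together with the exceptional sets from Lemma \ref{absolute}. Its $s$-neighbourhood has measure at most $C(r+r^{\alpha_{k-1}})$. So (ii) holds with $\alpha_k=\alpha_{k-1}/2$.
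\end{proof}

Because the gauge group does not depend on $t$, the proposition is stable under small perturbations.

\begin{corollary}\label{perturbed}
Fix $\eps$ and $s$, and let $\eta>0$ be sufficiently small in terms of them. Let $\ph$ be an $\fL$-valued $t$-solution, with $t\le\eta$ and $|\theta(\ph)|\le\eta$, of size $(B,1)$ on $K$ and $(Bs,s)$ on $K_0$. Then the conclusion of Proposition \ref{refinement} holds for $k=n-1$, with $C$ depending also on $B$, and with the equality in (ii) replaced by $|\psi-\omega_g|\le C(s)\eta$. The gauge has values in $\fL^{n-1}$, so $\theta(\psi)=\theta(\ph)$.
\end{corollary}
\begin{proof}
The reduction to a simplex is unchanged. On a simplex, $\ph-\theta\otimes Z$ has values in $\fL^{n-1}$, and its curvature for $\partial^0$ is at most $C(s)\eta$. By Lemma \ref{poincare}(b), $\ph$ lies within $C(s)\eta$ of an $\fL^{n-1}$-valued $0$-solution $\ph^0$. For small $\eta$, this solution satisfies the same size bounds up to a factor $2$. Let $a$ be the gauge that the proposition gives for $\ph^0$, and apply $a$ to $\ph$ using $\partial^t$. By \eqref{action}, the result is within $C(s)\eta$ of $e^a\ph^0$.
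\end{proof}

\section{Solutions with Positive Volume in Every Cell}\label{iterate}
In this section we prove the following statement. Let $\Omega=[0,1]^n$.

\begin{prop}\label{cells}
There are integers $2\le\Lambda<\Lambda'$ with $(\Lambda')^{n-1}<\Lambda^n$, and constants $c,C>0$, with the following property. For every $J$ there are meshes $\cK_0=\{\Omega\},\cK_1,\dots,\cK_J$ and a $1$-solution $\ph$ on $\Omega$ such that:
\begin{enumerate}
\item[(a)] each cell of $\cK_j$ of side $h$ is a union of cells of $\cK_{j+1}$ with sides in $[h/\Lambda',h/\Lambda]$;
\item[(b)] on each cell of $\cK_J$ of side $h$, the solution has size $(C,h)$ and volume at least $c$.
\end{enumerate}
\end{prop}

We begin by fixing the constants. Put
\[
\alpha=\frac{\alpha_{n-1}}{2n},\qquad \eps=\frac{\alpha}{4n},\qquad b=\frac1{10C_*}.
\]
Choose $C_0\ge2$ so that $\omega_g$ has size $(C_0/2,1)$ whenever $|g|\le2$. Then choose, in this order, a large power of two $\Lambda$, a small $v>0$, and a small $t_*>0$. Let $\Lambda'$ be a power of two in $[\Lambda^{1+3\eps},2\Lambda^{1+3\eps}]$. Put
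\[
\mu=v/C_1,\qquad \kappa=c_1v(\Lambda/\Lambda')^n,
\]
where $C_1$ and $c_1$ depend only on $n$ and are specified below. Constants written $C(\Lambda)$ do not depend on $v$ or $t$, and $C_n$ denotes constants depending only on $n$. Near a given cell we measure forms in \emph{cell units}, meaning coordinates in which that cell has side $1$.

The curvature of $\omega_g$ for $\partial^t$ is $O(t)$ and has no linear part. So if $|g|\le1$ and $t\le t_*$, Lemma \ref{poincare}(b) gives, on any ball of radius at most $C_nt^{-b}$, a $t$-solution $\ph_g$ with
\begin{equation}\label{local}
|\ph_g-\omega_g|\le t^{3/4},\qquad\theta(\ph_g)=\det g\,dx .
\end{equation}

A \emph{configuration of level $t$} consists of a mesh on $\Omega$, a $t$-solution $\ph$, and a division of the cells into \emph{good} and \emph{bad} ones, subject to three conditions.
\begin{enumerate}
\item[(C1)] On each cell of side $h$, the solution has size $(C_0,h)$.
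\item[(C2)] On each bad cell, $\theta$ is constant and the volume is $v$.
\item[(C3)] The good cells are grouped into \emph{patches}. The cells of a patch have the same side, and they touch neither $\partial\Omega$ nor another patch. For each patch $R$ there is a linear map $g$ with
\[
|g|\le\tfrac34+t^{b/2},\qquad(1-t^{b/2})\kappa\le\det g\le\mu .
\]
In cell units, $\ph|_R$ extends to a $t$-solution $\hat\ph$ on a ball containing the $t^{-b}$-neighbourhood of $R$, with $|\hat\ph-\omega_g|\le t^{1/2}$ and $\theta(\hat\ph)=\det g\,dx$.
\end{enumerate}

Passing to a finer scale magnifies the error $\hat\ph-\omega_g$. We reduce it beforehand by cutting each patch along walls. The cells in the walls become bad and need volume comparable to $v$, which is more than a good cell has. They get it from a shear in a direction that $g$ almost annihilates.

\begin{lemma}\label{cut}
Given a configuration of level $t\le t_*$, we can change $\ph$ and declare some good cells bad so that the following holds.
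\begin{enumerate}
\item[(i)] On each cell of side $h$, the solution has size $(2C_0,h)$.
\item[(ii)] On each bad cell $\theta$ is constant and the volume lies in $[c_2v,2v]$, where $c_2=c_2(n)>0$.
\item[(iii)] Condition (C3) holds with $t^{b/2}$ replaced by $2t^{b/2}$, and with $t^{1/2}$ improved to $t^{3/4}$. All cells touching a patch have the same side as its own cells.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in cell units on a patch $R$. There is a unit vector $\nu$ with $|g\nu|\le(\det g)^{1/n}\le v^{1/n}$. Choose orthonormal coordinates $y_i$ in which $\nu=n^{-1/2}(1,\dots,1)$. Put
\[
L=t^{-b},\qquad m=\mu/\det g,\qquad\text{so that}\qquad 1\le m\le C(\Lambda).
\]
The \emph{walls} are the slabs $|y_i-jL|\le10n$, for $j\in\mathbb Z$. Let $u$ be the $L$-periodic function with $u(0)=0$ that has slope $m$ on $[-10n,10n]$ and constant slope $-m'$ on the rest of a period. Then $|u|\le C_nm$ and $m'\le C(\Lambda)t^b$. Define
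\[
F=\sum_iu(y_i),\qquad\chi=\min\{1,\dist_\infty(\cdot,\R^n\setminus R)\},\qquad\Psi(x)=x+\chi(x)F(x)\nu .
\]
The map $\Psi$ is the identity on $\partial R$ and moves points by at most $C_nm\le t^{-b}$. Replace $\ph$ on $R$ by $\Psi^*\hat\ph$. This is again a $t$-solution on $\Omega$. Since
\[
g\,D\Psi=g+g\nu\otimes d(\chi F),
\]
the change in $\ph$ is at most $C(\Lambda)(v^{1/n}+t^{1/2})$. The new volume density is
\[
\bigl(1+\partial_\nu(\chi F)\bigr)\det g .
\]
Its absolute value is at most $C_n\mu$. Where $\chi=1$ it is positive, and inside a wall it is then at least $\mu/(2\sqrt n)$.

Let $\Pi$ be a component of the complement of the walls. Let $R_\Pi$ be the union of the cells $Q$ whose concentric enlargement $5Q$ lies in $R\cap\Pi$. The sets $R_\Pi$ are the new patches, and all other cells of $R$ become bad. On the union of the corresponding cubes $3Q$, the map $\Psi$ agrees with a single affine map $\Psi_\Pi$. The matrix $g'=g\,D\Psi_\Pi$ satisfies
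\[
|g'-g|\le\sqrt n\,m',\qquad\det g'=(1-\sqrt n\,m')\det g ,
\]
which gives the bounds on $g'$ in (iii).

On the convex hull of these cubes $3Q$, the solutions $\Psi_\Pi^*\hat\ph$ and $\ph_{g'}$ from \eqref{local} differ by at most $C(\Lambda)t^{1/2}$. The hull has diameter at most $C_nL$. By Lemma \ref{poincare}(a), they are related by a gauge bounded by $t^{1/4}$. Cut it off so that it is unchanged on $R_\Pi$ and vanishes outside the cubes $3Q$, and apply it. This gives (iii). It changes volumes by $O(t^{1/4})$, which is negligible compared with $\mu$.

Each newly bad cell is joined, by a chain of at most $C_n$ bad cells meeting in faces, to one of the following: an old bad cell, or a cell inside a wall on which $\chi=1$. To find the chain, follow a generic short segment to the complement of $R$, or into a nearby wall and on to its middle. Cells on which $\chi\not\equiv1$ have chains of the first kind.

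Let each cell with a chain of the first kind receive volume $C_n\mu$ along its chain, enough to bring its volume up to at least $\mu$. If $C_1$ is large, an old bad cell gives up at most $v/2$ in this way. Let each remaining newly bad cell receive a small fixed multiple of $\mu$ from its wall cell. Finally, make $\theta$ constant on each bad cell. This gives (ii). All changes to $\ph$ were small, so (i) holds.
\end{proof}

\begin{lemma}\label{step}
If $\Lambda t\le t_*$, a configuration of level $t$ gives rise to a configuration of level $\Lambda t$. Each old cell of side $h$ is a union of new cells with sides in $[h/\Lambda',h/\Lambda]$.
\end{lemma}
\begin{proof}
First apply Lemma \ref{cut}. The words \emph{old good} and \emph{old bad} refer to its output. Triangulate the mesh and let $K_0$ be the union of the good cells. Apply Corollary \ref{perturbed} with $s=1/\Lambda$ and $\eta=Cv$. The hypothesis on $K_0$ holds because $\ph$ is within $t^{3/4}$ of $\omega_g$ there. Then apply $\delta_\Lambda$. We obtain a $\Lambda t$-solution, still called $\ph$, and all volumes have been multiplied by $\Lambda^n$.

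\smallskip\noindent\emph{Old bad cells.}
Divide an old bad cell $Q$ of side $h$ into new cells of side $h/\Lambda'$. The solution has size $(C\Lambda^\eps,h/\Lambda)$ on $Q$. By \eqref{rules}, it has size $(1,h/\Lambda')$ if $\Lambda$ is large.

Group the new cells into dyadic blocks of side comparable to $\Lambda^{\alpha-1}h$. Call a block \emph{clean} if it misses the exceptional sets $E_\sigma$. By a covering argument, the proportion of blocks that are not clean is at most
\[
C\Lambda^{n\alpha}\Lambda^{-\alpha_{n-1}}\le C\Lambda^{-\alpha}.
\]
In each clean block, the cells that do not touch its boundary form a new patch. All other new cells in $Q$ are bad. They are connected through faces, and their number is at most $C(\Lambda')^n\Lambda^{-\alpha}$. On a clean block, in the new cell units,
\begin{equation}\label{clean}
|\ph-\omega_{g_0}|\le C(\Lambda)v,\qquad\det g_0=0,\qquad|g_0|\le C\Lambda^{1+\eps}/\Lambda'\le\tfrac12 .
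\end{equation}

\smallskip\noindent\emph{Old patches.}
Divide the cells of an old patch, of side $h$, into cells of side $h/\Lambda$. Those not touching the boundary of the patch form a new patch. In the new cell units $g$ is unchanged, and the error $t^{3/4}$ is multiplied by at most $\Lambda^n$. So (C3) holds at level $\Lambda t$, provided $\Lambda^{b/2}\ge2$.

Next, repeatedly bisect every cell of the old patch that touches its boundary, until those cells have side $h/\Lambda'$. The result is a mesh on $\Omega$. Declare all cells of these boundary layers bad, and assign each of them to a nearby old bad cell that touches its layer. An old bad cell receives at most $C_n(\Lambda')^{n-1}$ layer cells. Their total volume is nonnegative and at most $C_n\Lambda^{n-1}v$.

\smallskip\noindent\emph{Sharing the volume.}
For an old bad cell $Q$, let $S$ consist of the new bad cells contained in $Q$ or assigned to it. Let $G$ consist of the new good cells in $Q$. By the choice of $\eps$, as $\Lambda\to\infty$,
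\[
\#S\le C(\Lambda')^n\Lambda^{-\alpha}+C_n(\Lambda')^{n-1}=o(\Lambda^n),\qquad\tfrac12(\Lambda')^n\le\#G\le(\Lambda')^n .
\]
The total volume $V$ of $S\cup G$ lies between $c_2v\Lambda^n$ and $3v\Lambda^n$. Define $\kappa_Q$ by
\[
V=v\,\#S+\kappa_Q\,\#G .
\]
With $c_1=c_2/2$ and $\Lambda$ large, we get $\kappa\le\kappa_Q\le6v(\Lambda/\Lambda')^n\le\mu$.

On a clean block, write the singular matrix in \eqref{clean} as $g_0=U_1DU_2$, with $U_1,U_2\in SO(n)$ and $D\ge0$ diagonal. For some $0<\tau\le\kappa_Q^{1/n}$, the matrix $g=g_0+\tau U_1U_2$ has determinant $\kappa_Q$. Also $|g|\le\frac34$. Let $\ph_g$ be the solution \eqref{local} at level $\Lambda t$. By Lemma \ref{poincare}(a), a gauge bounded by $C(\Lambda)v^{1/n}$ takes $\ph$ to $\ph_g$ on the block. Cut it off in the boundary layer of the block and apply it. The new patch now satisfies (C3), and the volume of the block is unchanged.

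Each cell of $G$ now has volume $\kappa_Q$, so the total volume of $S$ is $v\,\#S$. The cells of $S$ are joined by chains of at most $C(\Lambda)$ new bad cells. Move volume along these chains to achieve (C2). These last changes to $\ph$ are at most $C(\Lambda)v^{1/n}$. Before them the solution had size $(1,h')$, or was close to some $\omega_g$ with $|g|\le1$, on every new cell of side $h'$. So (C1) holds when $v$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cells}]
Start at level $\Lambda^{-J}t_*$ with the single bad cell $\Omega$. As solution take $e^{\beta\otimes Z}0$, where $d\beta=-v\,dx$ and $|\beta|\le v$. Apply Lemma \ref{step} $J$ times, and then apply $\delta_{1/t_*}$. We obtain a $1$-solution of size $(C_0/t_*,h)$, in which every cell has volume at least $\frac12\kappa t_*^{-n}$. None of the constants depends on $J$.
\end{proof}

\section{Removing the Folds}\label{branched}
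A piecewise linear (PL) map between oriented $n$-manifolds is \emph{positive} if it is an orientation-preserving embedding on each $n$-simplex of some triangulation. We now convert a map of uniformly positive degree into a positive map.

Let $\cT$ be a linear triangulation of $\R^n$ with finitely many vertex stars up to similarity. For a cube $Q$ that is a subcomplex, let $|Q|$ be the number of its $n$-simplices. Let $|\partial Q|$ be the number of these that meet its boundary.

\begin{prop}\label{fold}
Let $f\colon\R^n\to M$ be simplicial on $\cT$. Let $\cP_1,\cP_2,\dots$ be partitions of $\R^n$ into cubes that are subcomplexes, each partition refining the next. Suppose that:
\begin{enumerate}
\item[(i)] $\sup_{Q\in\cP_m}|Q|<\infty$ for each $m$;
\item[(ii)] $\sup_{Q\in\cP_m}|\partial Q|/|Q|\to0$ as $m\to\infty$;
\item[(iii)] $\int_Qf^*\vol\ge c|Q|$ for all cubes of all the partitions, where $c>0$.
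\end{enumerate}
Then $M$ is quasiregularly elliptic.
\end{prop}

In this section distances in the source are combinatorial, and all complexes have bounded valence. A subdivision, map or homeomorphism has \emph{finite type} if it is described, simplex by simplex, by finitely many PL models.

A simplicial map to $M$ has only finitely many restrictions to balls of a given radius, up to isomorphism. So a construction that takes place within a bounded distance of each of a family of sites can be done with finitely many models. If the neighbourhoods overlap, we colour the sites with finitely many colours, so that sites of one colour are far apart, and treat one colour at a time. All constructions below have finite type for this reason. We use standard facts on PL general position \cite[Chapter 5]{RS}.

The first step is in the spirit of Alexander's construction of branched coverings of spheres \cite{Al}, and of Hopf's cancellation of preimages of opposite sign.

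\begin{lemma}\label{handles}
Under the hypotheses of Proposition \ref{fold}, there is a positive map of finite type $X\to M$, where $X$ is obtained from $\R^n$ by a finite type family of oriented $0$-surgeries. Each surgery is performed on two balls at bounded distance from each other.
\end{lemma}
\begin{proof}
By general position, applied one simplex at a time, we may assume that $f$ is nondegenerate. This changes $\int_Qf^*\vol$ by $O(|\partial Q|)$. Subdivide so that $f$ maps each $n$-simplex isomorphically onto a simplex of a triangulation $T$ of $M$. Call these $n$-simplices \emph{sheets}. Each is positive or negative.

We use \emph{small cubes} $Q\in\cP_m$ and \emph{large cubes} $B\in\cP_{m'}$, with $m<m'$ chosen below. Let $Q^-$ be the union of the simplices of $\cT$ in $Q$ that miss $\partial Q$. It contains at most $C_3|Q|$ sheets. The signed numbers of its sheets over two simplices of $T$ differ by $O(|\partial Q|)$. By (ii) and (iii), all these numbers are at least $c_3|Q|$ if $m$ is large. Match each negative sheet in $Q^-$ with its own positive sheet in $Q^-$ over the same simplex. Call the unmatched positive sheets \emph{free}. There are at least $c_3|Q|$ free sheets over each $n$-simplex of $T$.

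\smallskip\noindent\emph{Spreading out the singular values.}
Let $p$ be a large integer. By general position, there are PL homeomorphisms $h_1,\dots,h_p$ of $M$, isotopic to the identity, such that no point lies in more than $n$ of the sets $h_j(T^{(n-1)})$. Let $T_j$ be the edgewise subdivision of $T$ of order $k_j$, where $1\ll k_1\ll\dots\ll k_p$. These subdivisions have valence bounded in terms of $T$ alone.

For an $n$-simplex $\Delta$ of $T$, let $\Delta_j\subset\Delta$ be the simplex on which all barycentric coordinates are at least $1/k_j$. It is a subcomplex of $T_j$. Let $Z_j$ be the image under $h_j$ of the complement of the interiors of all the $\Delta_j$. If the $k_j$ grow fast enough, the image $D$ under $h_j$ of any simplex of $T_j$ has two properties:
\begin{itemize}
\item it meets at most $n$ of the sets $Z_i$;
\item for each $i\le j$, it meets at most $V$ simplices of $h_i(T_i)$, where $V$ depends only on $T$.
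\end{itemize}
Every sufficiently small set has both properties, for all $i$.

Give each small cube an index $j\in\{1,\dots,p\}$. If $m'$ is large compared with $m$, we can do this so that, in each large cube $B$, the cubes of any one index contain at most $2|B|/p$ simplices of $\cT$. On $Q^-$ replace $f$ by $h_j\circ f$, where $j$ is the index of $Q$. Keep $f$ on $\partial Q$. In the collar between them, use the isotopy and general position to extend to a nondegenerate map. Subdivide the collars so finely that the images of their simplices have the two properties above. The collar models do not depend on $m$. Hence the collars in $B$ contain $o(|B|)$ simplices as $m\to\infty$.

\smallskip\noindent\emph{Choosing partners.}
We divide the negative region into balls called \emph{pieces}. In a negative sheet of index $j$ over $\Delta$, the part over $h_j(\Delta_j)$ is one \emph{large} piece. The parts over the remaining simplices of $h_j(T_j)$ are \emph{small} pieces. The negative simplices in the collars are also small pieces.

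For each piece we choose a \emph{partner}: a ball with the same image, lying in the interior of a positive sheet in the same large cube. We require the partners to be pairwise disjoint. For a large piece we use the matched sheet. For the small pieces of $B$ we use free sheets, and we choose greedily, in order of increasing index and with the collar pieces last.

Let $D$ be the image of the current piece. It misses $Z_i$ for all but $n$ indices $i$. So at least $c_3(1-2n/p)|B|$ free sheets in $B$ contain a copy of $D$ in their interior. The number of earlier small pieces in $B$ whose images meet $D$ is at most
\[
2nVC_3|B|/p+o(|B|).
\]
The constants $c_3$, $C_3$ and $V$ do not depend on $p$. If we choose $p$ large and then $m$ large, some free sheet is available.

\smallskip\noindent\emph{Cancellation.}
Remove the interiors of all pieces and all partners. Glue the boundary of each piece to the boundary of its partner, by the identification given by the map. Call the result $X$. Only positive simplices remain, so the induced map $X\to M$ is positive.

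To identify $X$, note that the partners have disjoint exterior collars. The gluing puts such a collar in the place of each piece, and the collar is a copy of the piece with a smaller ball removed. So $X$ is the manifold obtained by one $0$-surgery for each piece. The surgeries are oriented because a piece and its partner have opposite signs.
\end{proof}

The second step cancels the handles. It uses the correspondence between band surgery on a branch set and surgery on a double cover, due to Montesinos \cite{Mo}. For related constructions in low dimensions see \cite{BE}.

\begin{lemma}\label{loops}
Let $X$ be a connected, noncompact, oriented triangulated $n$-manifold of bounded valence, and let $F\colon X\to M$ be a positive simplicial map. Let $\{\gamma\}$ be a finite type family of disjoint embedded loops of bounded length. Then a manifold obtained from $X$ by a finite type surgery on these loops, with some framings, has a positive map of finite type to $M$.
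\end{lemma}
\begin{proof}
Let $M^\circ$ be the complement of the $(n-2)$-skeleton of $M$, and fix $y_0\in M^\circ$. Over $M^\circ$ the map $F$ is a connected covering of infinite degree. Since $M$ is simply connected, $\pi_1(M^\circ,y_0)$ is generated by finitely many meridians. The $i$-th meridian follows a path $\lambda_i$ to a small ball $U_i=D^2\times D^{n-2}$ centred in an $(n-2)$-simplex, goes around $\partial D^2\times0$, and returns. We take the $U_i$ disjoint.

Each component $W$ of $F^{-1}(U_i)$ is a ball. On it $F$ is the product of the identity with the cone on a $k$-fold covering of the circle, where $k$ is bounded.

\smallskip\noindent\emph{Making the branching simple.}
Colour the components $W$ so that two components within distance $R$ have different colours. The number $R$ is fixed below. Change $F$ inside each $W$, relative to its boundary, so that over a neighbourhood of $D^2\times0$ it is the product of the identity with a simple branched covering of $D^2$. This covering has $k-1$ distinct branch values. The change is made by the Alexander trick, with the cone parameter depending on the point of $D^{n-2}$. Use disjoint sets of branch values for different colours.

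In each disc $D^2\times0$, join the end of $\lambda_i$ to all the branch values by arcs with disjoint interiors. For each simple branch point over this disc, consider the path from $y_0$ along $\lambda_i$ and the arc to its branch value. Exactly two lifts of this path end at the branch point. Join their initial points by an edge.

This defines a graph $\Gamma$ with vertex set $F^{-1}(y_0)$. The edges coming from one component $W$ connect the $k$ vertices that lead into $W$. So $\Gamma$ is connected and infinite. Each $\gamma$ is homotopic, within a bounded distance, to the lift of a bounded word in the meridians. Since the $W$ are balls, $\gamma$ is also homotopic to a closed edge path
\[
x_0,x_1,\dots,x_r=x_0
\]
of bounded length. After a cyclic permutation, $x_0$ is adjacent to a vertex $z$ that is not on this path. None of the bounds so far depends on $R$. Take $R$ much larger than all of them.

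\smallskip\noindent\emph{An arc whose two lifts form $\gamma$.}
Let $w_j$ be the loop at $y_0$ that goes out to the branch value of the edge $x_{j-1}x_j$, encircles that value alone, and returns. Its lift at $x_{j-1}$ is homotopic to this edge. Its lift at $z$ is closed and null-homotopic. Indeed, $z$ is not an end of the edge, and no other nearby component has this branch value.

Let $\beta$ be the path from $y_0$ to the branch value of the edge $zx_0$. The path $\beta^{-1}w_1\cdots w_r\beta$ has two lifts, through $x_0$ and through $z$, which start and end at the simple branch point of that edge. Together they form a loop homotopic to $\gamma$.

Perturb this path to an embedded arc with distinct ends on the same sheet of simple branch values, and with interior missing all branch values. Its two lifts now form an embedded circle $\gamma'$. Finitely many arcs suffice for all the loops $\gamma$. By general position and colouring, we may take these arcs disjoint and use different arcs for nearby loops. Then the circles $\gamma'$ are disjoint. We may also take the loops $\gamma$ disjoint from them.

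\smallskip\noindent\emph{Surgery.}
Let $N$ be a thin regular neighbourhood of one of the arcs. The component of $F^{-1}(N)$ containing $\gamma'$ is the double cover of the ball $N$ branched over two parallel $(n-2)$-discs. It is $S^1\times D^{n-1}$. Join the two discs by a tube along the arc. The double cover branched over the resulting cylinder is $D^2\times S^{n-2}$, with the same map on the boundary.

To see this, use coordinates $(u,x,y)\in\R\times\R\times\R^{n-2}$, in which the two branch sets are $\{u=0,\ x^2-|y|^2=\pm1\}$. The double covers are $\{(p+iq)^2=x^2-|y|^2\mp1+iu\}$. They are the level sets $x^2+q^2-|y|^2-p^2=\pm1$, which differ by surgery on a circle. Making this replacement for every $\gamma'$ gives a positive map on the surgered manifold.

Finally, each $\gamma'$ is homotopic to $\gamma$ within a bounded region. As $n\ge4$, the homotopy can be made to miss all the other circles. Homotopic circles in a manifold of dimension at least four are ambient isotopic \cite{Hu}. Treating one colour at a time, we get a homeomorphism of $X$ of finite type that takes every $\gamma'$ to the corresponding $\gamma$.
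\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
Take $X$ from Lemma \ref{handles}. Join the two balls of each $0$-surgery by an arc of bounded length, with the arcs disjoint and missing the other balls. Then $X$ is obtained from $\R^n$ by replacing disjoint balls with punctured copies of $S^1\times S^{n-1}$. Apply Lemma \ref{loops} to the circles $S^1\times\mathrm{pt}$. Surgery on such a circle, with any framing, turns $S^1\times S^{n-1}$ into $S^n$. So the surgered manifold is homeomorphic to $\R^n$ by a PL homeomorphism of finite type.

We obtain a positive map $\R^n\to M$ that is simplicial on a finite type subdivision of $\cT$. Up to similarities of the source, it has only finitely many affine pieces, and each preserves orientation. The triangulation of $M$ is bi-Lipschitz. Hence the map is nonconstant, locally Lipschitz and quasiregular.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
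Quasiregular maps from $\R^n$ lift to $\widetilde M$ and project to $M$. So we may assume that $M$ is simply connected. If $M$ is quasiregularly elliptic, the embedding exists by \cite{HP}.

Conversely, suppose that the embedding exists. If $n\le3$, then $M$ is diffeomorphic to $S^n$, by Perelman's theorem when $n=3$, and we can use the inverse of stereographic projection. Let $n\ge4$.

For each $J$, take the meshes $\cK_j$ and the solution $\ph$ from Proposition \ref{cells}. Apply Theorem \ref{shadow} to the triangulation of $\cK_J$ and the model $\xi_M$. We get a map $f_J\colon\Omega\to M$, simplicial on a subdivision of fixed order, with
\[
f_J^*\vol=\theta(\ph)-da_Z,\qquad|a_Z|\le Ch^{1-n}\ \text{ on each cell of side }h.
\]
Let $Q$ be a cell of $\cK_{J-m}$, and let $N_Q$ be the number of cells of $\cK_J$ that it contains. By Proposition \ref{cells}(a),
\[
\Lambda^{nm}\le N_Q\le(\Lambda')^{nm},
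\]
and at most $C(\Lambda')^{(n-1)m}$ of these cells meet $\partial Q$. Since $(\Lambda')^{n-1}<\Lambda^n$, the proportion of boundary cells tends to zero with $m$, uniformly in $J$ and $Q$. By Stokes' theorem, for all $m\ge m_0$,
\begin{equation}\label{degree}
\int_Qf_J^*\vol\ge cN_Q-C(\Lambda')^{(n-1)m}\ge\tfrac c2N_Q .
\end{equation}

It remains to let $J\to\infty$. We choose the base point as in Zalcman's rescaling lemma. Let $Q_J$ be a cell of $\cK_J$ that maximizes the ratio of its distance from $\partial\Omega$ to its side, and let $\rho_J$ be this ratio. All sides are at most $\Lambda^{-J}$, so $\rho_J\to\infty$. Translate and dilate so that $Q_J=[0,1]^n$.

By maximality, for large $J$ every cell meeting $B(0,\rho_J/4)$ has side at least $\frac12$. Since touching cells have comparable sides, a cell at distance $r$ from the origin has side at most $C(1+r)$. So on each bounded set there are only finitely many possibilities for $\cK_J$, for $f_J$, and for $\cK_{J-m}$ with $m$ fixed. Along a diagonal subsequence, all of these are eventually constant on every bounded set.

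In the limit we obtain a triangulation $\cT$ of $\R^n$ with finitely many vertex stars up to similarity, and a simplicial map $f\colon\R^n\to M$. The limits of the meshes $\cK_{J-m}$, for $m\ge m_0$, form a sequence of partitions of $\R^n$. By the counts above and \eqref{degree}, they satisfy the hypotheses of Proposition \ref{fold}. Therefore $M$ is quasiregularly elliptic. \qed

\end{document}
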